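\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem*{corollary*}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\Aut}{\mathsf{Aut}}
\newcommand{\SAut}{\mathsf{SAut}}
\newcommand{\Out}{\mathsf{Out}}
\newcommand{\Mod}{\mathsf{Mod}}
\newcommand{\tr}{\operatorname{\mathsf{tr}}}
\newcommand{\Jac}{\operatorname{\mathsf{Jac}}}
\newcommand{\bx}{\mathsf{Box}}

\begin{document}
\title[Stationary measures and free groups]
{A stiff action of the automorphism group of a free group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a compact Lie group. For large $n$, every stationary measure
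of the product replacement walk on $\Hom(F_n,G)$ is invariant. If $G$ is
connected, the walk equidistributes from every representation with dense
image. The proof rests on a criterion for the invariance of stationary
measures on any compact manifold.
\end{abstract}
\maketitle

\section*{Introduction}

Let $G$ be a compact Lie group. A basis of the free group $F_n$
identifies $\Hom(F_n,G)$ with $G^n$. A \emph{Nielsen move} replaces one
coordinate $x_i$ by $x_ix_j^{\pm1}$ or $x_j^{\pm1}x_i$, where $j\ne i$.
These $4n(n-1)$ moves generate the subgroup $\SAut(F_n)$ of index two in
$\Aut(F_n)$. Let $\mu_n$ be the uniform measure on them. The
corresponding random walk on $G^n$ is the \emph{product replacement
walk} \cite{CLMNO}.

A probability measure $\nu$ is \emph{$\mu$-stationary} if
$\sum_g\mu(g)\,g_*\nu=\nu$. Following Furstenberg \cite{Fur}, an action
is \emph{stiff} if all its stationary measures are invariant. Our main
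result is:

\begin{maintheorem}\label{thm:A}
If $n$ is sufficiently large in terms of $\dim G$, then every
$\mu_n$-stationary probability measure on $\Hom(F_n,G)$ is
$\SAut(F_n)$-invariant.
\end{maintheorem}

\begin{corollary*}
Suppose that $G$ is connected and $n$ is sufficiently large in terms of
$G$. Let $X_t$ be the product replacement walk, started at any
$n$-tuple which generates a dense subgroup. Then the law of $X_t$
converges weakly to Haar measure on $G^n$. Almost surely, so do the
empirical measures $\frac1T\sum_{t<T}\delta_{X_t}$.
\end{corollary*}

We expect stiffness for all $n>2$ and all finitely supported generating
measures. We do not prove this: our estimates are particular to $\mu_n$
and need $n$ large. They give no rate of convergence.

Goldman \cite{Gol} proved that $\Out(F_n)$ is ergodic on
$\Hom(F_n,G)/G$ when $n>2$ and $G$ is connected and locally a product
of copies of $\mathsf{SU}(2)$ and $\mathsf U(1)$. Gelander \cite{Gel}
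proved Goldman's conjecture that this holds for all connected $G$.
Ergodicity concerns almost every starting point. For large $n$, Cantat,
Dupont and Martin-Baillon \cite{CDM} classified all orbit closures and
all invariant measures. However, the limit distributions of a random
walk are a priori only stationary, so stiffness is needed before this
classification applies to them.

When $G$ is a torus the action is linear, and stiffness is due to
Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM} and to Benoist
and Quint \cite{BQ}. In the nonlinear setting, stationary measures have
been classified on the Markov surfaces, which are character varieties
of dimension two \cite{CDM0}.

Theorem~\ref{thm:A} comes from a general criterion. Let $\mu$ be a
countably supported probability measure on the $C^1$ diffeomorphisms of
a compact manifold $M$. Assume that $\sum\mu(g)\log L(g)<\infty$, where
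$L(g)$ is the larger of the Lipschitz constants of $g$ and $g^{-1}$.
Let $\nu$ be an ergodic stationary measure. A $\nu$-measurable subbundle
$U\subset TM$ is \emph{invariant} if $Dg(U_x)=U_{gx}$ for
$g\in\operatorname{supp}\mu$ and almost every $x$. The sum of its
Lyapunov exponents is
\[
\lambda(U)=\iint\log\Jac(Dg|U_x)\,d\mu(g)\,d\nu(x).
\]

\begin{maintheorem}\label{thm:B}
If $\lambda(U)\ge0$ for every invariant subbundle $U$, including $TM$,
then $\nu$ is invariant under the support of $\mu$.
\end{maintheorem}

When all Lyapunov exponents are nonnegative, this is the invariance
principle of Ledrappier \cite{Led} and Avila and Viana \cite{AV}. Brown
and Rodriguez Hertz \cite{BR} on surfaces, and Brown, Eskin, Filip and
Rodriguez Hertz \cite{BEFR} in higher dimension, obtain finer
information about $\nu$ by drift arguments, under further hypotheses.
Theorem~\ref{thm:B} allows zero exponents, which always occur on
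$\Hom(F_n,G)$ when conjugation has orbits of positive dimension.

Its proof compares entropy with dimension in the spirit of Ledrappier
and Young \cite{LY}. We average over scales as Hochman and Shmerkin do
\cite{HS}. The use of submodularity to compare boxes of different shapes
is an idea from B\'enard and He \cite{BH}. What we add is that the
resulting dimension function has a Harder--Narasimhan filtration, which
consists of invariant subbundles.

The criterion also applies to surface groups, with no condition relating
the genus to $G$.

\begin{maintheorem}\label{thm:C}
Let $S$ be a closed orientable surface of genus at least $3$, and let
$\Gamma$ be the level three subgroup of its mapping class group
$\Mod(S)$. There is a probability measure $\mu$ with support $\Gamma$
such that, for every compact Lie group $G$, every $\mu$-stationary
measure on $\Hom(\pi_1S,G)/G$ is $\Gamma$-invariant. In particular,
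every $\Mod(S)$-orbit closure carries a $\Mod(S)$-invariant probability
measure.
\end{maintheorem}

\section{Ergodic theory of stationary measures}

In this section we prove Theorem~\ref{thm:B}. Put $d=\dim M$ and embed
$M$ in some $\R^N$. Write $B(x,\delta)$ for Euclidean balls and $B_x$
for the unit ball of $T_xM$. The letter $g$ denotes an element of the
support of $\mu$.

Since $g_*\nu\le\nu/\mu(g)$, the measure $g_*\nu$ has a density $r_g$
with respect to $\nu$. The \emph{Furstenberg entropy}
\[
h=\iint\log r_g(gx)\,d\mu(g)\,d\nu(x)
\]
is an average of relative entropies. Thus $h\ge0$, with equality only if
$\nu$ is invariant.

We use two elementary facts. First, if $\Psi$ is a finite measurable
function and $\Psi(gx)-\Psi(x)$ is integrable, then
\begin{equation}\label{eq:cob}
\iint\big(\Psi(gx)-\Psi(x)\big)\,d\mu\,d\nu=0 .
\end{equation}
This follows by truncating $\Psi$ and applying dominated convergence.
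Consequently $\lambda$ may be computed with any measurable norm for
which the logarithm of the Jacobian is integrable, and $\lambda$ is
additive in exact sequences of invariant bundles.

Second, if $\theta,\theta'$ are finite measures on $\R^N$ and $L\ge1$,
then
\begin{equation}\label{eq:cover}
\int\frac{\theta'(B(x,L\delta))}{\theta(B(x,\delta))}\,d\theta(x)
\le C_NL^N\theta'(\R^N).
\end{equation}
To see this, partition $\R^N$ into cubes of diameter $\delta/2$, and
bound the denominator below by the mass of the cube containing $x$. It
follows that the positive part of the logarithm of the integrand is
bounded in $L^2(\theta)$, uniformly in $\delta$. For probability
measures the bound is $O(1+\log L)$.

\subsection{Averaging over scales}
A \emph{body} is a compact symmetric convex neighborhood of the origin.
Given a basis $e_1,\dots,e_d$ of $T_xM$ and $a\in\R^d$, put
\[
\bx(a)=\Big\{\sum c_ie_i\;:\;|c_i|\le e^{-a_i}\Big\}.
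\]
Write $\vee$ and $\wedge$ for the coordinatewise maximum and minimum.
The next lemma measures how much mass is lost, at a typical small scale,
when a ball is replaced by another body.

\begin{lemma}\label{lem:F}
There are constants $\alpha,C\ge0$ and, for almost every $x$, a function
$F_x$ on the bodies in $T_xM$, measurable in $x$, with the following
properties.
\begin{enumerate}
\item[(a)] $F_x(B_x)=0$, the function $F_x$ is decreasing under
inclusion, and $F_x(rK)=F_x(K)-\alpha\log r$.
\item[(b)] $F_{gx}(Dg\,K)-F_{gx}(Dg\,K')=F_x(K)-F_x(K')$.
\item[(c)] $\iint F_x\big((D_xg)^{-1}B_{gx}\big)\,d\mu\,d\nu\le-h$.
\item[(d)] For every basis, the function $f(a)=F_x(\bx(a))$ satisfies
\[
f(a\vee b)+f(a\wedge b)\le f(a)+f(b)+C .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Cover $M$ by finitely many charts, and assign one of them to each point
in a Borel way. In a chart, regard $\nu$ as a finite measure on $\R^d$
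and bodies as subsets of $\R^d$. For $s\in\R$ define
\[
\ell_s(x;K,K')=\log\frac{\nu(x+e^{-s}K')}{\nu(x+e^{-s}K)} .
\]
By \eqref{eq:cover}, this is bounded in $L^2(\nu)$ uniformly in $s$.

Call a body \emph{rational} if it is a polytope with rational vertices.
Along some sequence $T\to\infty$, the averages of $\ell_s$ over $[0,T]$
converge weakly in $L^2(\nu)$ for all rational pairs. Mazur's lemma then
gives probability densities $p_k$, each a convex combination of uniform
densities on intervals $[0,T]$ with $T\ge k$, such that the \emph{mean}
\[
\ell(x;K,K')=\lim_{k\to\infty}\int\ell_s(x;K,K')\,p_k(s)\,ds
\]
exists in $L^2(\nu)$ and almost everywhere, for all rational pairs.

The $p_k$ are asymptotically invariant under translation. Hence
$\ell(x;rK,rK')=\ell(x;K,K')$ for rational $r>0$, so $\ell(x;K,rK)$ does
not depend on $K$. It is monotone in $r$ and additive in $\log r$, so it
equals $\alpha(x)\log r$ with $\alpha(x)\ge0$.

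Every body lies between $K$ and $(1+\epsilon)K$ for some rational $K$.
So at almost every $x$ the mean exists for all pairs of bodies. For the
same reason, the mean is unchanged if $x+\delta K$ is replaced by sets
which, for each $\epsilon>0$, lie between $x+(1\pm\epsilon)\delta K$
when $\delta$ is small. Define $F_x(K)=\ell(x;K,B_x)$.

By the Besicovitch differentiation theorem, for almost every $x$ and
every rational $K$,
\[
\frac{\nu\big(g(x+\delta K)\big)}{\nu(x+\delta K)}
\longrightarrow\frac1{r_g(gx)}\in(0,\infty)
\qquad(\delta\to0).
\]
The limit does not depend on $K$, and $g(x+\delta K)$ is asymptotic to
$gx+\delta\,Dg\,K$ in the above sense. This proves (b). In particular
$\alpha(gx)=\alpha(x)$. By ergodicity $\alpha$ is constant, which proves
(a).

For (c), the function $H(x)=-\log\nu(B(x,\delta))$ is integrable, so
$H(gx)-H(x)$ has integral zero. Write this difference as
\[
\log\frac{\nu(B(x,\delta))}{\nu(g^{-1}B(gx,\delta))}
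+\log\frac{g_*\nu(B(gx,\delta))}{\nu(B(gx,\delta))},
\]
and average it over $\delta=e^{-s}$ against $p_k$. By \eqref{eq:cover},
the first term has norm $O(1+\log L(g))$ in $L^2(\nu)$. Its mean is
$F_x((D_xg)^{-1}B_{gx})$. The second term tends to $\log r_g(gx)$ almost
everywhere. By \eqref{eq:cover}, its negative part is bounded in
$L^2(\nu)$ uniformly in $g$. Uniform integrability and Fatou's lemma
give (c).

By (a), it suffices to prove (d) for rational bases and for side lengths
which are powers of $2$. Let $K_1,K_2,K_3,K_4$ be the boxes of $a$, $b$,
$a\vee b$, $a\wedge b$. Let $\mathcal P_i$ be the grid whose cells have
half the side lengths of $\delta K_i$. Then $\mathcal P_3$ is the common
refinement of $\mathcal P_1$ and $\mathcal P_2$, and both of these
refine $\mathcal P_4$. Summing over cells gives, for any probability
measure $\theta$,
\[
\int\frac{\theta(\mathcal P_1(x))\,\theta(\mathcal P_2(x))}
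{\theta(\mathcal P_3(x))\,\theta(\mathcal P_4(x))}\,d\theta\le1,
\qquad
\int\frac{\theta(x+\delta K_i)}{\theta(\mathcal P_i(x))}\,d\theta\le3^d.
\]
Also $\mathcal P_i(x)\subset x+\delta K_i$. By Jensen's inequality,
\[
\int\log\frac{\theta(x+\delta K_1)\,\theta(x+\delta K_2)}
{\theta(x+\delta K_3)\,\theta(x+\delta K_4)}\,d\theta\le2d\log3 .
\]
Take for $\theta$ the normalized restriction of $\nu$ to a Borel set $E$
on which the assigned chart is constant. The integrand is bounded in
$L^2(\theta)$. By the density theorem, its mean at almost every $x\in E$
is $f(a\vee b)+f(a\wedge b)-f(a)-f(b)$. So this function has average at
most $2d\log 3$ over every such $E$. This proves (d).
\end{proof}

\subsection{A canonical filtration}
Fix $x$ and a basis of $T_xM$, and subtract a constant from $f$ so that
$f(0)=0$. Apply (d) with $b=(c,\dots,c)$, and use (a). This gives
\begin{equation}\label{eq:split}
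f(a)\ge f(a\wedge c)+f\big((a-c)^+\big)-C\qquad(c\in\R).
\end{equation}

For a subspace $V\subset T_xM$, put
\[
\phi_V(s)=F_x\big(B_x\cap(V+e^{-s}B_x)\big)\qquad(s\ge0).
\]
In any basis containing a basis of $V$, this body is comparable,
uniformly in $s$, to the box with $a_i=0$ on $V$ and $a_i=s$ otherwise.
Taking an orthonormal basis, \eqref{eq:split} gives
\[
\phi_V(s+s')\ge\phi_V(s)+\phi_V(s')-C',
\]
with $C'$ independent of $x$ and $V$. So we may define
\[
\psi_x(V)=\alpha-\lim_{s\to\infty}\frac{\phi_V(s)}s
=\alpha-\sup_{s>0}\frac{\phi_V(s)-C'}s .
\]
One can think of $\psi_x(V)$ as the dimension of $\nu$ along $V$.

The last formula shows that $\psi_x(V)$ is jointly measurable, and upper
semicontinuous in $V$. By (a), $\psi_x$ is increasing, with
$\psi_x(0)=0$ and $\psi_x(T_xM)=\alpha$. By (b),
$\psi_{gx}(Dg\,V)=\psi_x(V)$. Any two subspaces are spanned by subsets
of one basis, so (d) gives
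\begin{equation}\label{eq:super}
\psi_x(V)+\psi_x(V')\le\psi_x(V+V')+\psi_x(V\cap V').
\end{equation}

\begin{lemma}\label{lem:HN}
There are invariant subbundles $U_1\subset\dots\subset U_q=TM$ and
constants $c_j\ge0$ such that, for almost every $x$ and every subspace
$V\subset T_xM$,
\[
\psi_x(V)\le\sum_jc_j\dim(V\cap U_{j,x}),
\]
with equality for $V=T_xM$.
\end{lemma}

\begin{proof}
Fix $x$ and put $U_0=0$. Given $U_{j-1}\ne T_xM$, let
\[
\sigma_j=\max_{V\supsetneq U_{j-1}}
\frac{\psi(V)-\psi(U_{j-1})}{\dim V-\dim U_{j-1}} .
\]
The maximum is attained by upper semicontinuity. By \eqref{eq:super},
the sum of two maximizers is a maximizer. Let $U_j$ be the largest one.
Then $\sigma_1>\dots>\sigma_q\ge0$.

For any $V$, apply \eqref{eq:super} to $V\cap U_j$ and $U_{j-1}$:
\begin{align*}
\psi(V\cap U_j)-\psi(V\cap U_{j-1})
&\le\psi\big((V\cap U_j)+U_{j-1}\big)-\psi(U_{j-1})\\
&\le\sigma_j\big(\dim(V\cap U_j)-\dim(V\cap U_{j-1})\big).
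\end{align*}
Summing over $j$ gives the inequality, with
$c_j=\sigma_j-\sigma_{j+1}$ and $\sigma_{q+1}=0$. For $V=T_xM$ each step
is an equality.

The $U_j$ and $\sigma_j$ are measurable in $x$ by the measurable maximum
theorem. They are determined by $\psi_x$, so they are invariant. By
ergodicity, $q$, $\dim U_j$ and $\sigma_j$ are constant.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}
Choose $x$ with law $\nu$ and, independently, $g_1,g_2,\dots$ with law
$\mu$. The associated skew product is ergodic. Let $A_t$ be the
derivative of $g_t\cdots g_1$ at $x$, and let $K_t\subset T_xM$ be the
preimage of the unit ball under $A_t$. By (b), $F_x(K_t)$ is a Birkhoff
sum of the integrand in (c). Hence, almost surely,
\begin{equation}\label{eq:upper}
\lim_{t\to\infty}\tfrac1tF_x(K_t)\le-h .
\end{equation}

Oseledets' theorem gives exponents $\chi_1<\dots<\chi_r$ and a flag
$V_1\subset\dots\subset V_r=T_xM$ with the following property. Choose a
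basis containing a basis of each $V_i$, and put $a_k=\chi_i$ when
$e_k\in V_i\setminus V_{i-1}$. Then $K_t$ lies between
$e^{\pm o(t)}\bx(ta)$. Apply \eqref{eq:split} successively with
$c=t\chi_{r-1},\dots,t\chi_1$. We obtain
\begin{align}
\lim_{t\to\infty}\tfrac1tF_x(K_t)
&\ge\chi_1\alpha+\sum_{i<r}(\chi_{i+1}-\chi_i)\big(\alpha-\psi_x(V_i)\big)
\notag\\
&=\chi_r\alpha-\sum_{i<r}(\chi_{i+1}-\chi_i)\,\psi_x(V_i).
\label{eq:lower}
\end{align}

If $U$ is an invariant subbundle, choose the basis to contain a basis of
$U_x$ as well. Computing the growth rate of $\Jac(A_t|U_x)$ gives
\[
\lambda(U)=\chi_r\dim U-\sum_{i<r}(\chi_{i+1}-\chi_i)\dim(V_i\cap U_x).
\]
By Lemma~\ref{lem:HN}, the right side of \eqref{eq:lower} is therefore
at least $\sum_jc_j\lambda(U_j)$. Together with \eqref{eq:upper}, this
gives
\[
h\le-\sum_jc_j\lambda(U_j)\le0 .
\]
So $\nu$ is invariant. \qed

\section{The derivative of a Nielsen move}

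Identify $T_xG^n$ with $\g^n$ by $u_i=\dot x_ix_i^{-1}$, and give $\g$
an invariant inner product. The formulas below make sense for any
orthogonal representation $V$ in place of $\g$. We let $m=\dim V$, and
write $x_i$ also for its action on $V$.

The derivative $D_g$ of a Nielsen move changes only $u_i$. For the moves
$x_ix_j$, $x_ix_j^{-1}$, $x_jx_i$, $x_j^{-1}x_i$, the new values are
\[
u_i+x_iu_j,\qquad u_i-x_ix_j^{-1}u_j,\qquad
x_j(u_i+x_j^{-1}u_j),\qquad x_j^{-1}(u_i-u_j).
\]
Up to an orthogonal map, $D_g$ is thus the shear
$u_i\mapsto u_i+Ru_j$, where
\[
R\in\{\,x_i,\ -x_ix_j^{-1},\ x_j^{-1},\ -1\,\}.
\]
Its singular values lie in $[\frac12,2]$, and $|\det D_g|=1$. Put
$\partial_i=1-x_i$. The four values of $R$ satisfy
\begin{equation}\label{eq:sumR}
\sum R=-\partial_i\partial_j^\top .
\end{equation}
The coboundary map $\partial_x\colon V\to V^n$, given by
$v\mapsto(\partial_iv)_i$, satisfies $D_g\partial_x=\partial_{gx}$. Let
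$\cB_x$ be its image.

For a subspace $U\subset V^n$, define
\[
J_x(U)=2n\int\log\Jac(D_g|U)\,d\mu_n(g).
\]
We estimate $J_x$ first for subspaces of bounded dimension or
codimension, and then for the others. Matrix norms are Hilbert--Schmidt
norms unless stated otherwise.

\begin{lemma}\label{lem:small}
Let $A=(A_1,\dots,A_n)\colon\R^k\to V^n$ be an isometry onto $U$, and
put $E_j=A_j^\top A_j$. Then
\begin{align*}
J_x(U)&=\sum_j\log\det(1+E_j)-\frac{\|\partial_x^\top A\|^2}{2n}
+O_k(n^{-1/2}),\\
J_x(U^\perp)&=\sum_j\log\det(1+E_j)+\frac{\|\partial_x^\top A\|^2}{2n}
+O_k(n^{-1/2}).
\end{align*}
\end{lemma}

\begin{proof}
We have $\sum E_j=1$. For the shear with data $(i,j,R)$, the Gram matrix
of $D_gA$ is $1+E_j+Z+Z^\top$, where $Z=A_i^\top RA_j$. This matrix and
$1+E_j$ are both at least $\frac14$. By Taylor's formula, the logarithm
of its determinant is
\[
\log\det(1+E_j)+2\tr\big((1+E_j)^{-1}Z\big)+O\big(\|A_i\|^2\|A_j\|^2\big).
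\]
The error terms have sum $O_k(1)$.

Put $Y_i=\partial_i^\top A_i$ and $Y=\sum Y_i=\partial_x^\top A$. Average
the middle term over $R$ using \eqref{eq:sumR}, and sum over pairs
$i\ne j$. The result is
\[
-\tfrac12\sum_j\tr\big((1+E_j)^{-1}(Y-Y_j)^\top Y_j\big)
=-\tfrac12\|Y\|^2+O_k(\sqrt n).
\]
Here we used $\|Y_j\|\le2\|A_j\|$, $\|Y\|\le2\sqrt{nk}$ and
$\|(1+E_j)^{-1}-1\|\le\|A_j\|^2$. Dividing the total by $n-1$ gives the
first formula.

Since $|\det D_g|=1$, we have
$\Jac(D_g|U^\perp)=\Jac(D_g^{-\top}|U)$. The Gram matrix of
$D_g^{-\top}A$ is $1+E_i-Z-Z^\top$. The same computation gives the
second formula.
\end{proof}

Say that $x$ is \emph{spread} if
\[
\frac1n\sum_i\tr(x_iTx_i^{-1}T)\le\tfrac12\tr T^2
\]
for every traceless symmetric endomorphism $T$ of $V$.

\begin{lemma}\label{lem:middle}
Let $n\ge32$, $k=\dim U$ and $\kappa=k(1-k/nm)$. For some constant $C_m$
depending only on $m$, we have $J_x(U)\ge-C_m\sqrt\kappa$. If $x$ is
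spread, then
\[
J_x(U)\ge\frac{\kappa}{64}-C_m\sqrt\kappa .
\]
\end{lemma}

\begin{proof}
Let $P=(P_{ij})$ be the orthogonal projection onto $U$. For the shear
with data $(i,j,R)$,
\[
\Jac(D_g|U)^2=\det\left(1+
\begin{pmatrix}P_{ii}&P_{ij}\\P_{ji}&P_{jj}\end{pmatrix}
\begin{pmatrix}0&R\\R^\top&1\end{pmatrix}\right).
\]
Let the first block matrix range over the compact convex set of
symmetric matrices between $0$ and $1$. The determinant stays positive,
so its logarithm is Lipschitz there, with a constant depending only on
$m$. Replacing $P_{ij}$ and $P_{ji}$ by zero turns the determinant into
\[
\det\big(1+P_{jj}(1-R^\top P_{ii}R)\big).
\]
For symmetric $a,b$ between $0$ and $1$, put $Q(a,b)=\tr a(1-b)\ge0$.
Since $\log(1+s)\ge s/2$ on $[0,1]$,
\begin{equation}\label{eq:gain}
2\log\Jac(D_g|U)\ge\tfrac12Q(RP_{jj}R^\top,P_{ii})-O_m(\|P_{ij}\|).
\end{equation}
We have $\sum_{i\ne j}\|P_{ij}\|^2\le\|P-k/nm\|^2=\kappa$. Hence
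$\sum_{i\ne j}\|P_{ij}\|\le n\sqrt\kappa$, and the first assertion
follows.

Now suppose that $x$ is spread. Put $\bar P=\frac1n\sum P_{jj}$ and
$p=\tr\bar P=k/n$. The traceless part $T$ of $\bar P$ satisfies
$\tr T^2\le p-p^2/m=\kappa/n$. Therefore
\[
\sum_iQ(x_i\bar Px_i^{-1},\bar P)
\ge n\Big(p-\frac{p^2}m-\frac12\tr T^2\Big)\ge\frac\kappa2 .
\]
Since $Q(a,c)=\|a^{1/2}(1-c)^{1/2}\|^2$, inserting $1=(1-b)+b$ between
the two factors gives $Q(a,c)\le2Q(a,b)+2Q(b,c)$. Apply this with
$b=P_{ii}$ to obtain
\[
\sum_{i,j}\Big(Q(x_iP_{jj}x_i^{-1},P_{ii})+Q(P_{jj},P_{ii})\Big)
\ge\frac{n\kappa}4 .
\]
The terms with $i=j$ contribute at most $2\min(k,nm-k)\le4\kappa$. So the
terms with $i\ne j$ contribute at least $n\kappa/8$. These are the terms
of \eqref{eq:gain} with $R=x_i$ and $R=-1$. Summing \eqref{eq:gain} over
all moves and dividing by $4(n-1)$ gives the second assertion.
\end{proof}

\section{Large rank}

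To use Lemma~\ref{lem:middle}, we must know that a stationary measure
gives substantial mass to spread tuples. This comes from a Lyapunov
function, used as in \cite{EM}. The same function prevents escape of
mass in the next section.

Let $W$ be an orthogonal representation, and consider the symmetric
operator
\[
\bar x=\frac1{2n}\sum_i(x_i+x_i^{-1})
\]
on $W$. Define
\[
\Psi_W(x)=-\log\det(1-\bar x)-\tr\bar x\ \in[0,\infty].
\]
This function is continuous. It is infinite exactly when the $x_i$ have
a common nonzero fixed vector in $W$.

\begin{lemma}\label{lem:drift}
Where $\Psi_W$ is finite, a Nielsen move changes it by a bounded amount,
and
\[
n\int\big(\Psi_W(gx)-\Psi_W(x)\big)\,d\mu_n(g)
\le-\tfrac14\tr\bar x^2+O(n^{-1/2}).
\]
The constants depend only on $w=\dim W$.
\end{lemma}

\begin{proof}
We have $\partial_x^\top\partial_x=2n(1-\bar x)$ and
$D_g\partial_x=\partial_{gx}$. So $g$ changes $\log\det(1-\bar x)$ by
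$2\log\Jac(D_g|\cB_x)$, which is bounded. Apply Lemma~\ref{lem:small} to
$A=\partial_x(\partial_x^\top\partial_x)^{-1/2}$:
\[
J_x(\cB_x)=\sum_j\log\det(1+E_j)-w+\tr\bar x+O(n^{-1/2}).
\]
A move replaces $\tr x_i$ by $\tr(x_ix_j^{\pm1})$. Hence $n$ times the
average change of $\tr\bar x$ is $\tr\bar x^2-\tr\bar x+O(1/n)$. The left
side of the asserted inequality therefore equals
\[
w-\sum_j\log\det(1+E_j)-\tr\bar x^2+O(n^{-1/2}).
\]
Since $\sum\tr E_j=w$, the first two terms add up to at most
$\frac12\sum\tr E_j^2$.

Split $W=W'\oplus W''$, where $W'$ is spanned by the eigenvectors of
$\bar x$ with eigenvalue greater than $\sqrt{2/3}$. Accordingly
$A_jA_j^\top=Q_j'+Q_j''$, with $0\le Q'_j\le1$ and
$\sum\tr Q_j'=\dim W'$. On $W''$ the operator
$\partial_x^\top\partial_x$ is bounded below by a multiple of $n$, so
$Q_j''$ has operator norm $O(1/n)$. Thus
\[
\sum_j\tr E_j^2=\sum_j\tr(Q_j'+Q_j'')^2
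\le\dim W'+O(1/n)\le\tfrac32\tr\bar x^2+O(1/n),
\]
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By ergodic decomposition, we may assume that the stationary measure
$\nu$ is ergodic. The closure of the group generated by $x$ is unchanged
by Nielsen moves, so it is almost everywhere a fixed subgroup $H$. We
verify the hypothesis of Theorem~\ref{thm:B}.

Decompose $\g$ into irreducible real representations of $H$. This gives
an invariant splitting of the tangent bundle. Since $\lambda$ is
additive, it suffices to consider an invariant subbundle $U\subset V^n$,
where $V$ is irreducible of dimension $m\le\dim G$.

An invariant subbundle of $\cB$ has $\lambda=0$. Indeed, if $V$ is
trivial then $\cB=0$. Otherwise $\partial_x$ is injective, and in the
norm transported from $V$ the maps $D_g$ are isometries of $\cB$. By
additivity $\lambda(U)=\lambda(U+\cB)$, so we may assume that
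$U\supset\cB$. We may also assume that $U\ne\cB$ and $U\ne V^n$, since
$\lambda=0$ in these two cases. Recall that
\[
2n\lambda(U)=\int J_x(U_x)\,d\nu(x).
\]

Let $W$ be the space of traceless symmetric endomorphisms of $V$. Since
$V$ is irreducible, $H$ fixes no nonzero vector in $W$. By
Lemma~\ref{lem:drift} and \eqref{eq:cob},
\[
\int\tr\bar x^2\,d\nu=O_m(n^{-1/2}).
\]
A tuple with $\tr\bar x^2\le\frac14$ on $W$ is spread. So for large $n$
the spread tuples have measure at least $\frac12$. Lemma~\ref{lem:middle}
now gives
\[
2n\lambda(U)\ge\frac\kappa{128}-C_m\sqrt\kappa .
\]
This is nonnegative when $\kappa\ge\kappa_0=(128\,C_m)^2$. Otherwise $U$
has dimension or codimension at most $2\kappa_0$.

Suppose that the codimension is at most $2\kappa_0$. Apply the second
formula of Lemma~\ref{lem:small} to an isometry onto $U_x^\perp$. Since
$\log\det(1+E_j)\ge\frac12\tr E_j$, we get
$J_x(U_x)\ge\frac12-O_m(n^{-1/2})$. This is positive for large $n$.

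Finally, suppose that the dimension is at most $2\kappa_0$. Choose
$A=(A',A'')$, with $A'$ an isometry onto $\cB_x$. Then
$\partial_x^\top A''=0$, so the term $\|\partial_x^\top A\|^2$ in
Lemma~\ref{lem:small} is the same for $U_x$ and for $\cB_x$. Since
$A_jA_j^\top\le1$, concavity of $\log\det$ gives
\[
\log\det(1+A_jA_j^\top)-\log\det(1+A'_jA_j'^{\top})\ge\tfrac12\|A_j''\|^2.
\]
Summing over $j$, we find
\[
J_x(U_x)-J_x(\cB_x)\ge\tfrac12-O_m(n^{-1/2})>0
\]
for large $n$. Hence $\lambda(U)>\lambda(\cB)=0$.

All the lower bounds imposed on $n$ depend only on $m$.
Theorem~\ref{thm:B} now shows that $\nu$ is invariant.
\end{proof}

\section{Equidistribution}

In this section $G$ is connected. Put $G'=[G,G]$, let $\mathbb T=G/G'$,
and let $G_{\mathrm{ad}}$ be the adjoint group. A closed subgroup which
maps onto $G_{\mathrm{ad}}$ contains $G'$. If it also maps onto
$\mathbb T$, it equals $G$. The next two lemmas are known (compare
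\cite{Gel,CDM}), and we include short proofs.

\begin{lemma}\label{lem:detect}
There is an orthogonal representation $W_0$ of $G_{\mathrm{ad}}$ such
that a subgroup of $G_{\mathrm{ad}}$ is dense if and only if it fixes no
nonzero vector in $W_0$.
\end{lemma}

\begin{proof}
Let $H\subset G_{\mathrm{ad}}$ be a proper closed subgroup. If its Lie
algebra is not an ideal, the orthogonal projection onto it commutes with
$H$ but not with $G_{\mathrm{ad}}$.

If it is an ideal, then $H$ has finite image in some simple factor
$G_1$. By Jordan's theorem, this image has an abelian subgroup of index
at most a constant $b$. So $H$ permutes a nonempty set of at most $b$
lines in $\g_1\otimes\C$. Take a unit vector $v$ in each line. The
product of the functions $|\langle v,\cdot\rangle|^2$ is $H$-invariant.
It is not $G_1$-invariant, because $G_1$ is connected and preserves no
line.

So we may take for $W_0$ the space of real polynomials of degree at most
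$2b$ on the complexified Lie algebra, modulo the invariant ones. (In the
first case, use the quadratic form of the projection.)
\end{proof}

\begin{lemma}\label{lem:haar}
For large $n$, Haar measure is the only $\SAut(F_n)$-invariant
probability measure concentrated on tuples which generate a dense
subgroup.
\end{lemma}

\begin{proof}
Let $\nu$ be such a measure. For $I\subset\{1,\dots,n\}$, let $\Omega_I$
be the set where $(x_i)_{i\in I}$ generates a dense subgroup of
$G_{\mathrm{ad}}$. By Lemma~\ref{lem:detect}, the sets $\Omega_I$ with
$|I|=\dim W_0$ cover a set of full measure.

Condition on $(x_i)_{i\in I}$ and use the moves $x_j\mapsto x_jx_i$ with
$i\in I$ and $j\notin I$. This shows that $\nu|\Omega_I$ is invariant
under right multiplication by $G'$ in each coordinate outside $I$.
Haar-almost every pair generates a dense subgroup of $G_{\mathrm{ad}}$
\cite{Gel}. Hence $\Omega_I\subset\Omega_{I'}$ up to a null set, for
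every pair $I'$ disjoint from $I$. If $n\ge\max(5,\dim W_0+2)$, it
follows that the sets $\Omega_{I'}$ for pairs $I'$ all agree up to null
sets and have full measure. So $\nu$ is $(G')^n$-invariant.

It remains to show that the image of $\nu$ in $\mathbb T^n$ is Haar
measure. Its Fourier coefficients are constant on
$\mathsf{SL}(n,\Z)$-orbits. If $n>\dim\mathbb T$, the orbit of a nonzero
character contains $(\xi_1,\dots,\xi_{n-1},k\xi_1)$ for all $k\in\Z$,
for some $\xi_1,\dots,\xi_{n-1}$ with $\xi_1\ne0$. Averaging over $k$
bounds the coefficient by the measure of the set $\{\xi_1(x_n)=1\}$.

At almost every point of this set, some $\xi_1(x_j)$ with $j<n$ has
infinite order. The part where this happens for a given $j$ has disjoint
images under the powers of $x_n\mapsto x_nx_j$. So the set is null.
\end{proof}

\begin{proof}[Proof of the Corollary]
Let $\nu$ be a weak limit, either of the laws of $X_t$ or of the
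empirical measures. We show that $\nu$ is stationary and is concentrated
on tuples generating dense subgroups. Theorem~\ref{thm:A} and
Lemma~\ref{lem:haar} then finish the proof.

For the empirical measures, stationarity holds almost surely by
Breiman's law of large numbers \cite{Bre}. For the laws we argue as in
\cite{Ben}. The successive moves
\[
x_1\mapsto x_1x_2^{-1},\quad x_2\mapsto x_2x_3,\quad
x_1\mapsto x_1x_2,\quad x_2\mapsto x_2x_3^{-1}
\]
compose to the move $x_1\mapsto x_1x_3$. So $\mu_n^{*4}$ and
$\mu_n^{*5}$ both charge the identity. Foguel's theorem \cite{Fog} then
gives $\|\mu_n^{*(t+1)}-\mu_n^{*t}\|_1\to0$, and $\nu$ is stationary.

Let $W$ be $W_0$, or the real plane of a nontrivial character of
$\mathbb T$, and put $\Psi=\Psi_W$. There are countably many such $W$,
of bounded dimension. A tuple generates a dense subgroup exactly when
all these functions are finite. So it suffices to show that
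$\nu(\Psi=\infty)=0$.

The function $\Psi$ is bounded on $\{\tr\bar x^2\le\frac14\}$. By
Lemma~\ref{lem:drift}, for large $n$ there are $c,C,L_0>0$ such that the
increments of $\Psi$ are at most $C$ in absolute value, and have mean at
most $-c$ where $L_0<\Psi<\infty$. For small $\eta>0$ it follows that
\[
\mathbb E\,e^{\eta\Psi(X_{t+1})}\le(1-\eta c/2)\,
\mathbb E\,e^{\eta\Psi(X_t)}+O(1).
\]
These expectations are therefore bounded, which settles the case of the
laws.

For the empirical measures, consider $\max(\Psi,L)$ for integers
$L>L_0$. Its mean increment is at most $-c$ where $\Psi>L+C$, is zero
where $\Psi<L-C$, and is at most $C$ elsewhere. The function is
nonnegative. So the law of large numbers for martingales with bounded
increments gives, almost surely and for every limit $\nu$,
\[
c\,\nu(\Psi>L+C)\le C\,\nu(|\Psi-L|\le C).
\]
The right side tends to zero as $L\to\infty$.
\end{proof}

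\section{Surface groups}

We now prove Theorem~\ref{thm:C}. Here the hypothesis of
Theorem~\ref{thm:B} comes from the subharmonicity of Hodge volumes, as
in Forni's work \cite{For}. Put $\pi=\pi_1S$, and let $p\ge3$ be the
genus of $S$.

The moduli space of curves with level three structure is smooth and has
fundamental group $\Gamma$. The boundary of its Satake compactification
has codimension at least two. A general complete intersection curve
$\Sigma$ in it is therefore compact, and $\Lambda=\pi_1\Sigma$ maps onto
$\Gamma$ by the Lefschetz theorem \cite{GM}. The universal cover
$\widetilde\Sigma$ is the hyperbolic plane. It maps holomorphically and
equivariantly to Teichm\"uller space. Fix $\tau_0\in\widetilde\Sigma$.

We use the discretization of Lyons and Sullivan \cite{LS}, with the
moment bounds of \cite{BL}. It provides a probability measure $\check\mu$
on $\Lambda$, with full support and finite first moment, and stopping
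times $T_t$ of finite expectation for Brownian motion from $\tau_0$. The
position at time $T_t$ is within a bounded distance of $\gamma\tau_0$,
where $\gamma$ has law $\check\mu^{*t}$. By optional stopping, every
Lipschitz subharmonic function $u$ on $\widetilde\Sigma$ satisfies
\begin{equation}\label{eq:LS}
\sum_\gamma\check\mu^{*t}(\gamma)\,u(\gamma\tau_0)
\ge u(\tau_0)-C\operatorname{Lip}(u),
\end{equation}
with $C$ independent of $t$. Let $\mu$ be the image of $\check\mu$ under
inversion, pushed forward to $\Gamma$.

Present $\pi$ as the quotient of $F_{2p}$ by the usual product $c$ of
commutators. Lift each generator of $\Lambda$ to an automorphism of
$F_{2p}$ which fixes $c$ and induces its monodromy. Lift each
$\gamma\in\Lambda$ by means of a shortest word. This gives
diffeomorphisms of $G^{2p}$ with $\log L(\gamma)=O(|\gamma|)$, so the
moment condition of Theorem~\ref{thm:B} holds. A stationary measure on
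$\Hom(\pi,G)/G$ lifts to a conjugation-invariant measure on
$\Hom(\pi,G)\subset G^{2p}$, which is stationary for these
diffeomorphisms. It suffices to prove that each of its ergodic
components $\nu$ is invariant.

Over $\Hom(\pi,G)$, the tangent bundle of $G^{2p}$ has the invariant
filtration
\[
B^1(\pi,\g)\subset Z^1(\pi,\g)\subset Z^1(F_{2p},\g).
\]
The first term is a quotient of $\g$ by the coboundary map. The last
quotient embeds in $\g$ by evaluation at $c$. In the resulting norms the
derivative is an isometry on both. By additivity, it is enough to show
that $\lambda(U)\ge0$ for an invariant subbundle $U\subset H^1(S,\g)$.

Fix a representation $\rho$. Each $\tau\in\widetilde\Sigma$ determines a
Hodge norm on $H^1(S,\g_\rho)$. These norms define the period map, a
holomorphic and hence harmonic map from $\widetilde\Sigma$ to a Siegel
space. By the Schwarz lemma it is Lipschitz, uniformly in $\rho$. Siegel
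space is totally geodesic in the symmetric space of all inner products.
On the latter, the logarithm of the volume of a fixed basis of $U_\rho$
is convex and Lipschitz. Its composition $u_\rho$ with the period map is
therefore subharmonic and uniformly Lipschitz.

Compute Jacobians with the Hodge norm at $\tau_0$. Then
\[
\log\Jac(D\gamma|U_\rho)=u_\rho(\gamma^{-1}\tau_0)-u_\rho(\tau_0).
\]
Integrating \eqref{eq:LS} against $\nu$ gives $t\,\lambda(U)\ge-O(1)$ for
all $t$. Hence $\lambda(U)\ge0$, and Theorem~\ref{thm:B} applies.

Finally, an orbit closure is compact, so it carries a $\mu$-stationary
measure. This measure is $\Gamma$-invariant, and its average over
$\Mod(S)/\Gamma$ is $\Mod(S)$-invariant. \qed

\begin{thebibliography}{99}

\bibitem{AV}
A.~Avila and M.~Viana, \emph{Extremal Lyapunov exponents: an invariance
principle and applications}, Invent. Math. \textbf{181} (2010).

\bibitem{BL}
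W.~Ballmann and F.~Ledrappier, \emph{Discretization of positive harmonic
functions on Riemannian manifolds and Martin boundary}, S\'emin. Congr.
\textbf{1}, Soc. Math. France, 1996.

\bibitem{Ben}
T.~B\'enard, \emph{Equidistribution of mass for random processes on
finite-volume spaces}, Israel J. Math. \textbf{255} (2023).

\bibitem{BH}
T.~B\'enard and W.~He, \emph{Multislicing and effective equidistribution
for random walks on some homogeneous spaces}, arXiv:2409.03300.

\bibitem{BQ}
Y.~Benoist and J.-F.~Quint, \emph{Mesures stationnaires et ferm\'es
invariants des espaces homog\`enes}, Ann. of Math. \textbf{174} (2011).

\bibitem{BFLM}
J.~Bourgain, A.~Furman, E.~Lindenstrauss and S.~Mozes, \emph{Stationary
measures and equidistribution for orbits of nonabelian semigroups on the
torus}, J. Amer. Math. Soc. \textbf{24} (2011).

\bibitem{Bre}
L.~Breiman, \emph{The strong law of large numbers for a class of Markov
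chains}, Ann. Math. Statist. \textbf{31} (1960).

\bibitem{BEFR}
A.~Brown, A.~Eskin, S.~Filip and F.~Rodriguez Hertz, \emph{Measure
rigidity for generalized u-Gibbs states and stationary measures via the
factorization method}, arXiv:2502.14042.

\bibitem{BR}
A.~Brown and F.~Rodriguez Hertz, \emph{Measure rigidity for random
dynamics on surfaces and related skew products}, J. Amer. Math. Soc.
\textbf{30} (2017).

\bibitem{CDM0}
S.~Cantat, C.~Dupont and F.~Martin-Baillon, \emph{Dynamics on Markov
surfaces: classification of stationary measures}, arXiv:2404.01721.

\bibitem{CDM}
S.~Cantat, C.~Dupont and F.~Martin-Baillon, \emph{Rigidity of the
dynamics of $\mathrm{Aut}(F_n)$ on representations into a compact
group}, arXiv:2603.09456.

\bibitem{CLMNO}
F.~Celler, C.~Leedham-Green, S.~Murray, A.~Niemeyer and E.~O'Brien,
\emph{Generating random elements of a finite group}, Comm. Algebra
\textbf{23} (1995).

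\bibitem{EM}
A.~Eskin and G.~Margulis, \emph{Recurrence properties of random walks on
finite volume homogeneous manifolds}, in: Random walks and geometry, de
Gruyter, 2004.

\bibitem{Fog}
S.~Foguel, \emph{Iterates of a convolution on a non abelian group}, Ann.
Inst. H. Poincar\'e B \textbf{11} (1975).

\bibitem{For}
G.~Forni, \emph{Deviation of ergodic averages for area-preserving flows
on surfaces of higher genus}, Ann. of Math. \textbf{155} (2002).

\bibitem{Fur}
H.~Furstenberg, \emph{Stiffness of group actions}, in: Lie groups and
ergodic theory (Mumbai, 1996), Tata Inst. Fund. Res., 1998.

\bibitem{Gel}
T.~Gelander, \emph{On deformations of $F_n$ in compact Lie groups},
Israel J. Math. \textbf{167} (2008).

\bibitem{Gol}
W.~Goldman, \emph{An ergodic action of the outer automorphism group of a
free group}, Geom. Funct. Anal. \textbf{17} (2007).

\bibitem{GM}
M.~Goresky and R.~MacPherson, \emph{Stratified Morse theory}, Springer,
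1988.

\bibitem{HS}
M.~Hochman and P.~Shmerkin, \emph{Local entropy averages and projections
of fractal measures}, Ann. of Math. \textbf{175} (2012).

\bibitem{Led}
F.~Ledrappier, \emph{Positivity of the exponent for stationary sequences
of matrices}, Lecture Notes in Math. \textbf{1186}, Springer, 1986.

\bibitem{LY}
F.~Ledrappier and L.-S.~Young, \emph{The metric entropy of
diffeomorphisms, II}, Ann. of Math. \textbf{122} (1985).

\bibitem{LS}
T.~Lyons and D.~Sullivan, \emph{Function theory, random paths and
covering spaces}, J. Differential Geom. \textbf{19} (1984).

\end{thebibliography}

\end{document}
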